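# Roughly isometric hyperbolic planes in hyperbolic and relatively hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bonk and Kleiner proved that the hyperbolic plane embeds quasi-isometrically in every hyperbolic group that is not virtually free. We remove the multiplicative distortion. Every such group contains a single subset that, in every word metric and every geometric action, is isometric up to an additive constant to a plane of constant negative curvature. We prove the same for groups hyperbolic relative to arbitrary one-ended proper subgroups, when there is no relative splitting over a finite or parabolic subgroup. This also removes the nilpotency hypothesis from a theorem of Mackay and Sisto.

## 1. Introduction

### Previous results

Bonk and Kleiner [BK] proved that $\mathbb H^2$ embeds quasi-isometrically in a hyperbolic group if and only if the group is not virtually free. Their proof uses Tukia's theorem that complete, doubling, linearly connected spaces contain quasi-arcs [T]. Mackay [M] gave a direct proof of Tukia's theorem, and [HR] is a recent account. This method loses a multiplicative constant that rescaling need not remove.

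The strongest extension I know is due to Mackay and Sisto [MS, Theorems 1.2 and 1.3]. They embed $\mathbb H^2$ quasi-isometrically in every one-ended group that is hyperbolic relative to proper *virtually nilpotent* subgroups and does not split over a subgroup of a peripheral subgroup. They also obtain further examples by Dehn filling. Their construction needs a doubling Bowditch boundary, and doubling holds exactly when the peripheral subgroups are virtually nilpotent [MS, Proposition 4.5].

### New results

Let $G$ be finitely generated. Call a left-invariant pseudometric $\sigma$ on $G$ *admissible* if the identity map is a quasi-isometry from $\sigma$ to a word metric, and $\sigma$ is roughly geodesic. The latter means that, for some $C$, any two elements are the ends of a sequence $x_0,\dots,x_m$ with $\big|\sigma(x_i,x_j)-|i-j|\big|\le C$. Word metrics are admissible. So are orbit metrics of proper cocompact isometric actions on proper geodesic spaces.

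Call $\Pi\subset G$ a *rough plane* if for **every** admissible $\sigma$ there are $\kappa>0$, $C\ge0$ and a map $f:\mathbb H^2\to\Pi$, with $C$-dense image in $\Pi$, such that
$$\Big|\sigma(f(x),f(y))-\tfrac1\kappa\, d_{\mathbb H^2}(x,y)\Big|\le C\qquad\text{for all }x,y\in\mathbb H^2. \tag{1.1}$$
Thus $f$ is a $(1,C)$-quasi-isometric embedding of the plane of curvature $-\kappa^2$.

**Theorem A.** *A hyperbolic group contains a rough plane if and only if it is not virtually free.*

The multiplicative constant $1$ is optimal, and an additive error is unavoidable in a discrete group. The curvature cannot in general be prescribed: for a cocompact Fuchsian group acting on $\mathbb H^2$, only $\kappa=1$ is possible.

The quasi-circle of [BK, Corollary 2] improves accordingly.

**Corollary 1.** *Let a hyperbolic group that is not virtually free act geometrically on $Y$. Then $\partial Y$, with any visual metric, contains a bi-Lipschitz copy of a snowflaked circle $(S^1,|\cdot|^s)$ for some $s>0$. In particular it contains an Ahlfors regular quasi-circle.*

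A subset $\Pi\subset G$ is *Morse* if quasi-geodesics with endpoints in $\Pi$ stay within a distance of $\Pi$ depending only on their constants. If $G$ is hyperbolic relative to $\mathcal P$, then $\Pi$ is *transversal* [MS] if, for each $m$, its intersections with the $m$-neighbourhoods of peripheral cosets have uniformly bounded diameter.

**Theorem B.** *Let $G$ be an infinite finitely generated group, hyperbolic relative to a finite, possibly empty, family $\mathcal P$ of proper, finitely generated, one-ended subgroups. Suppose that $G$ does not split relative to $\mathcal P$ over a finite group or over a subgroup of a member of $\mathcal P$. Then $G$ contains a transversal, Morse rough plane.*

**Corollary 2.** *Let $G$ be finitely generated, one-ended, and hyperbolic relative to proper finitely presented subgroups. If $G$ does not split over a subgroup of a peripheral subgroup, then it contains a Morse rough plane. In particular, this holds for every infinite finitely presented group with property FA that is hyperbolic relative to proper subgroups.*

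Corollary 2 has a weaker hypothesis and a stronger conclusion than [MS, Theorem 1.2]. To my knowledge, even the existence of a quasi-isometrically embedded $\mathbb H^2$ is new in the generality of Theorem B and Corollary 2. We do not treat the avoidance of additional hyperbolic subgroups in [MS, Theorem 1.3]. Our planes are subsets, so they do not answer Gromov's surface subgroup question.

### Method

We refine simple chains of continua in the boundary, as in the classical proof of arcwise connectedness. The main point is to do this by a *local rule with finitely many states*. The result is then self-similar under elements of $G$, and self-similarity gives (1.1). Finiteness of the number of local configurations also replaces the doubling hypothesis.

We borrow several ideas: Cannon's cone types [C], collaring from substitution tilings [AP], and the pressure equation for graph-directed sets [MW]. The idea of making detours around parabolic points comes from [MS]. The reduction to one-ended groups and the passage from a sector to the whole plane follow [BK].

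## 2. Preliminaries

Until the proof of Theorem B is complete, $(G,\mathcal P)$ satisfies its hypotheses. Constants in $O(1)$, $\lesssim$ and $\asymp$ depend only on data already fixed.

### The cusped graph

Fix a finite generating set $S$ containing generating sets of the members of $\mathcal P$, and let $d_S$ be the word metric. The cusped graph $X$ of [GM] is obtained from the Cayley graph by attaching a *horoball* to each peripheral coset $gP$. The horoball has vertices $(x,k)$ for $x\in gP$ and integers $k\ge0$, where $(x,0)=x$. It has vertical edges from $(x,k)$ to $(x,k+1)$, and horizontal edges from $(x,k)$ to $(y,k)$ when $0<d_P(x,y)\le2^k$. If $\mathcal P=\emptyset$, then $X$ is the Cayley graph.

The graph $X$ is locally finite and hyperbolic. We identify it with its vertex set, on which $G$ acts freely, and write $d$ for its metric. Elements of $G$ at bounded $d$-distance are at bounded $d_S$-distance, and $d\le d_S$ on $G$.

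For $v=(x,k)$, call $k$ the *depth* of $v$ and put $\bar v=x$. Elements $v\in G$ have depth $0$ and $\bar v=v$. The set $X_D$ of vertices of depth at most $D$ consists of finitely many $G$-orbits.

Let $Z=\partial X$ and $\overline X=X\cup Z$. Let $o=1\in G$, and call $|v|=d(o,v)$ the *level* of $v$. All rays are geodesic. Extend the Gromov product
$$(x|y)_w=\tfrac12\big(d(w,x)+d(w,y)-d(x,y)\big)$$
to $x,y\in\overline X$ by taking the infimum of lower limits along sequences of vertices. Write $(x|y)=(x|y)_o$. For vertices,
$$(x|y)_v=(x|y)-|v|+(o|x)_v+(o|y)_v. \tag{2.1}$$

We fix an integer $\delta\ge1$ for which the following standard facts hold (see [BH, III.H]).

* $(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta$ for $x,y,z\in\overline X$.
* Geodesic triangles, including ideal ones, are $\delta$-slim.
* Every geodesic $[x,y]$ has a vertex within $(x|y)_w+\delta$ of $w$.
* Rays from $o$ to $\xi$ and $\eta$ are $\delta$-close at each time $t\le(\xi|\eta)$.

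For fixed $w$, the product $(\cdot|\cdot)_w$ is bounded on $K\times K'$ whenever $K,K'\subset\overline X$ are disjoint and compact.

For small $\varepsilon>0$, the usual chain construction [V, §5] gives a symmetric function $\rho$ on $\overline X\times\overline X$ that satisfies the triangle inequality and $\rho(x,y)\asymp e^{-\varepsilon(x|y)}$. It restricts to a visual metric on $Z$, while $\rho(v,v)>0$ for vertices. Put $r(v)=e^{-\varepsilon|v|}$. Since $(v|x)+(o|x)_v=|v|+O(1)$,
$$\rho(v,x)\asymp r(v)\,e^{\varepsilon(o|x)_v}\qquad(v\in X,\ x\in\overline X). \tag{2.2}$$
If $|v|=|v'|$, then $(o|v')_v=d(v,v')/2$. In that case $\rho(v,v')\lesssim r(v)$ implies $d(v,v')=O(1)$.

### The boundary

We use one deep result: under our hypotheses, **$Z$ is connected, locally connected, and has no cut point.**

For $\mathcal P=\emptyset$ the group is one-ended, and this is due to Bestvina–Mess, Bowditch and Swarup [BM, B1, S]. For $\mathcal P\ne\emptyset$, the boundary is connected because there is no relative splitting over a finite group [B2]. By [DH, Theorem 1.1], a connected Bowditch boundary is locally connected, and it has a cut point only if $G$ splits relative to $\mathcal P$ over a subgroup of a member of $\mathcal P$.

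Thus $Z$ is a Peano continuum. It has more than one point, since $G$ is infinite and the peripheral subgroups are proper. Every connected open $U\subset Z$ is path connected, and every compact subset of $U$ lies in a connected open set whose closure is contained in $U$.

Each horoball has a single limit point, called *parabolic*. The stabilizer of a parabolic point $p$ is conjugate to a member of $\mathcal P$, and acts properly and cocompactly on $Z\setminus\{p\}$.

**Lemma 2.1.** *If $U$ is an open neighbourhood of a parabolic point $p$, then some punctured neighbourhood of $p$ lies in one component of $U\setminus\{p\}$. Consequently, deleting finitely many parabolic points from a connected open set leaves it connected.*

*Proof.* Let $P$ be the stabilizer of $p$. Choose a connected open $O$, relatively compact in $Z\setminus\{p\}$, such that $PO=Z\setminus\{p\}$ and $O\cap sO\ne\emptyset$ for all $s$ in a finite generating set of $P$. By properness, $gO\subset U$ for all but finitely many $g\in P$.

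Since $P$ is one-ended, these $g$ include a cofinite set $P'$ that is connected in the Cayley graph of $P$. Then $P'O$ is a connected subset of $U\setminus\{p\}$. Its complement in $Z\setminus\{p\}$ is relatively compact there, so it contains a punctured neighbourhood of $p$.

If $U$ is connected, every component of $U\setminus\{p\}$ accumulates at $p$. This gives the second assertion. ∎

### Geodesics of bounded depth

The next lemma is well known. We include a proof.

**Lemma 2.2.** *Let $g,g'\in G$ be joined by an $X$-geodesic $\gamma\subset X_D$.*

*(a) Every $(\lambda,\lambda)$-quasi-geodesic in $(G,d_S)$ from $g$ to $g'$ is at Hausdorff distance at most $C(D,\lambda)$ from $\gamma$ in $X$.*

*(b) If $\sigma$ is admissible, $a\in G$ and $(g|g')_a\le E$, then*
$$|\sigma(g,a)+\sigma(a,g')-\sigma(g,g')|\le C(D,E,\sigma).$$

*Proof.* There is $L=L(D)$ with $d_S(\bar u,\bar u')\le L\,d(u,u')$ for $u,u'\in\gamma$. Let $\pi$ be a closest point projection to $\gamma$. By hyperbolicity there is $C_0=C_0(\delta)$ such that $d(x,y)\le d(x,\gamma)$ implies $d(\pi x,\pi y)\le C_0$.

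Let $(x_i)$ be the quasi-geodesic, and fix an integer $k\ge2\lambda LC_0$. Suppose that $x_i$ and $x_j$ are within $2\lambda k$ of $\gamma$, but the terms between them are not. Grouping the steps in blocks of $k$ gives
$$d(\pi x_i,\pi x_j)\le C_0\big((j-i)/k+2\big).$$
Hence
$$\frac{j-i}{\lambda}-\lambda\le d_S(x_i,x_j)\le\frac{j-i}{2\lambda}+C(D,\lambda),$$
which bounds $j-i$. So all the $x_i$ are uniformly close to $\gamma$. Their projections run from one end of $\gamma$ to the other with bounded jumps, which proves (a).

A rough geodesic for $\sigma$ from $g$ to $g'$ is a uniform quasi-geodesic for $d_S$. Since $d(a,\gamma)\le E+\delta$, part (a) shows that it passes uniformly close to $a$. This proves (b). ∎

## 3. Continua that avoid the cusps

Call a compact set $K\subset Z$ *$D$-thick* if, for each vertex $x$, there is $n$ such that every ray from $x$ to a point of $K$ lies in $X_D$ from time $n$ on. This property is preserved by $G$ and by finite unions. If the condition holds for $x=o$, then $K$ is $(D+\delta)$-thick, by slimness of triangles.

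The action on $X$ is non-elementary, so $G$ contains a loxodromic element. Let $\xi_\pm$ be its fixed points, and put $W=G\{\xi_+,\xi_-\}$. The powers of this element form a quasi-geodesic of depth zero. Hence there is $D_0$ such that every point of $W$ is $D_0$-thick. In particular, no point of $W$ is parabolic.

**Proposition 3.1.** *There is $D$ such that, for every $\omega\in\overline X$, every nonempty finite subset of $W\setminus\{\omega\}$ lies in a $D$-thick continuum contained in $Z\setminus\{\omega\}$.*

*Proof.* It suffices to join two points. If $\mathcal P=\emptyset$, any path in $Z\setminus\{\omega\}$ will do. Assume $\mathcal P\neq\emptyset$.

**Step 1: estimates.** For a parabolic point $p$, let $H_p$ be its horoball. Let $g_p$ be a point of the underlying coset closest to $o$. Put $t_p=|g_p|$ and $r_p=e^{-\varepsilon t_p}$. Only finitely many $p$ have $r_p$ above a given positive number.

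A geodesic $[o,g_p]$ followed by the vertical ray at $g_p$ is a ray to $p$. Two of these rays cannot be $\delta$-close when both are at depth greater than $\delta$ in different horoballs. So there is $c_0>0$ with
$$\rho(p,q)\ge c_0\min\{r_p,r_q\}\qquad\text{for parabolic }p\ne q. \tag{3.1}$$

If $(x|p)\ge t_p+D_0+\delta+1$, a ray from $o$ to $x$ has depth greater than $D_0$ at some time after $t_p$. So there is $c_1>0$ such that, for each $x\in W$,
$$\rho(x,p)\ge c_1r_p\qquad\text{for all but finitely many }p. \tag{3.2}$$

Let $w\in H_p$ have depth $k$. Then $|w|\ge t_p+k$, and $d(w,(g_p,n))\le n-k+1$ for large $n$. It follows that $(w|p)\ge\frac12(|w|+t_p+k)-O(1)$. If $w$ lies on a ray from $o$ to $\xi$, then $(\xi|w)\ge|w|-O(1)$, and so
$$(\xi|p)\ge\tfrac12(|w|+t_p+k)-O(1)\ge t_p+k-O(1). \tag{3.3}$$

Finally, since $g_p$ lies on a ray from $o$ to $p$, tree approximation gives $(\xi|p)_{g_p}=\max\{(\xi|p)-t_p,0\}+O(1)$. Therefore
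$$\rho(g_p^{-1}\xi,g_p^{-1}p)\asymp\min\{\rho(\xi,p)/r_p,\,1\}. \tag{3.4}$$

**Step 2: one detour.** Fix $0<\alpha<\min\{1,c_1,c_0/9\}$. We claim that there are $0<\beta<\alpha'<\alpha$ with the following property. For every parabolic $p$, any two points of $Z$ at distance $\alpha'r_p$ from $p$ are joined by a path in
$$\{\xi\in Z:\ \beta r_p\le\rho(\xi,p)\le\alpha r_p\}.$$

Let $\Lambda$ be the constant in (3.4). The point $p_0=g_p^{-1}p$ takes only finitely many values. Let $U$ be the open ball of radius $\alpha/\Lambda$ about $p_0$. By Lemma 2.1, for small $\alpha'$ the compact set
$$\{\xi:\ \alpha'/\Lambda\le\rho(\xi,p_0)\le\Lambda\alpha'\}$$
lies in one component of $U\setminus\{p_0\}$. It therefore lies in a path connected subset of $U$ at positive distance from $p_0$. Translating by $g_p$ and using (3.4) proves the claim.

**Step 3: all detours.** Let $x,y\in W\setminus\{\omega\}$. Choose a connected open set $O\subset Z$ containing $x,y$ whose closure misses $\omega$. Choose $\theta>0$ so small that:

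* the closed $4\theta$-neighbourhood of $O$ in $Z$ misses $\omega$;
* the inequality in (3.2) holds for both $x$ and $y$ whenever $r_p\le\theta$.

Call $p$ *large* if $r_p>\theta$. There are finitely many large points, so by Lemma 2.1 some path $K_0\subset O$ from $x$ to $y$ avoids them all. List the other parabolic points as $q_1,q_2,\dots$, with $r_j:=r_{q_j}$ nonincreasing. Let $\Delta_j$ be the closed ball of radius $\alpha r_j$ about $q_j$. It contains neither $x$ nor $y$.

Define paths $K_j$ inductively. If $K_{j-1}$ meets the closed ball of radius $\alpha'r_j$ about $q_j$, replace the part between its first and last visits by a path from Step 2. Otherwise put $K_j=K_{j-1}$. In both cases $\rho(K_j,q_j)\ge\beta r_j$.

Let $j>i$ and $z\in K_j\setminus K_i$. Tracing back the detours gives indices $i<l_1<\dots<l_s\le j$ such that $\Delta_{l_1}$ contains a point $z'\in K_i$, consecutive balls in this list meet, and $z\in\Delta_{l_s}$.

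If $\Delta_l$ meets $\Delta_{l'}$ and $l<l'$, then (3.1) gives $c_0r_{l'}\le2\alpha r_l$, so $r_{l'}\le r_l/2$. Summing diameters,
$$\rho(z,z')\le4\alpha r_{l_1}. \tag{3.5}$$
If $p$ is large or is one of $q_1,\dots,q_i$, then (3.1) also gives
$$\rho(z',p)\ge(c_0-\alpha)r_{l_1}\ge8\alpha r_{l_1}.$$
So $\rho(z,p)\ge\frac12\rho(z',p)$. For such $p$ we conclude that
$$\rho(K_j,p)\ge\tfrac12\rho(K_i,p)\qquad(j\ge i). \tag{3.6}$$

Let $K$ be a subsequential Hausdorff limit of the $K_j$. It is a continuum containing $x$ and $y$. It misses $\omega$, by (3.5) with $i=0$. By (3.6), it misses the large points and satisfies $\rho(K,q_j)\ge\beta r_j/2$ for all $j$.

Now apply (3.3) to rays from $o$ to $K$. In the horoballs $H_{q_j}$, their depth is bounded by a constant $D_1$ that depends on $\beta$ but not on $x,y,\omega$. In the finitely many horoballs of large points, their vertices have bounded level. So $K$ is $(D_1+\delta)$-thick. ∎

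## 4. Tiles of finitely many types

Fix $D$ from Proposition 3.1 and put $V=X_D$. We will attach a continuum $T(v)\subset Z$ to each $v\in V$.

Put $F(v)=\bar v\{\xi_+,\xi_-\}$. The Gromov product of these two points at $v$ is uniformly bounded. So there is $A_0$ such that, for each $v\in V$, some $\xi\in F(v)$ has $(o|\xi)_v\le A_0$. Put $A_1=A_0+\delta$ and
$$F'(v)=\bigcup_{v'\in V,\ d(v,v')\le\delta}F(v'),\qquad E(v)=\{\xi\in F'(v):(o|\xi)_v\le A_1\}.$$
These are finite subsets of $W$, and
$$E(v)\cap E(v')\ne\emptyset\qquad\text{if }v,v'\in V,\ d(v,v')\le\delta. \tag{4.1}$$

**Lemma 4.1.** *There is $A\ge A_1$ such that, for each $v\in V$, some $D$-thick continuum $T$ satisfies*
$$E(v)\subset T\subset\{\xi\in Z:(o|\xi)_v\le A\}.$$

*Proof.* Fix one of finitely many orbit representatives $v_0\in V$, and a nonempty subset $E\subset F'(v_0)$. Let $\Omega$ be the closure in $\overline X$ of
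$$\{x\in X:(x|\xi)_{v_0}\le A_1\text{ for all }\xi\in E\}.$$
It is compact and disjoint from $E$.

For each $\omega\in\Omega$, Proposition 3.1 gives a $D$-thick continuum $K_\omega\supset E$ that misses $\omega$. Choose a compact neighbourhood $U_\omega$ of $\omega$ disjoint from $K_\omega$. Then $(\cdot|\cdot)_{v_0}$ is bounded on $U_\omega\times K_\omega$. Cover $\Omega$ by finitely many $U_\omega$. Let $A\ge A_1$ exceed the resulting bounds for all choices of $v_0$ and $E$.

Given $v=gv_0$, take $E=g^{-1}E(v)$. Then $g^{-1}o\in\Omega$ lies in one of the chosen $U_\omega$, and $T=gK_\omega$ works. ∎

Suppose that $(o|\xi)_v\le A$, that $w$ lies on a ray from $o$ to $\xi$, and that $|w|\ge|v|$. By (2.2), $\rho(v,w)\le\rho(v,\xi)+\rho(\xi,w)\lesssim r(v)$. Using (2.2) again, fix an integer $B>A$ such that in this situation we always have
$$(o|w)_v<B-\delta. \tag{4.2}$$

Define $\tau_v(x)=\min\{(o|x)_v,B\}$. Say that $g\in G$ *matches* $v$ if $\tau_{gv}(gx)=\tau_v(x)$ for all $x\in X$. The same equality then holds for $x\in Z$. In this case we say that $v$ and $gv$ have the same *type*. This is an equivalence relation. Since the action is free, $g$ matches $v$ whenever $v$ and $gv$ have the same type.

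The next lemma is a version of Cannon's finiteness of cone types.

**Lemma 4.2.** *(a) There are finitely many types in $V$.*

*(b) Suppose that $g$ matches $v$, that $(o|w)_v<B-\delta$, and that $d(v,w)\ge2B+\delta$. Then $g$ matches $w$, and $|gw|-|gv|=|w|-|v|$.*

*Proof.* Put $o'=g^{-1}o$. Then $g$ matches $v$ exactly when $(o|x)_v=(o'|x)_v$ whenever either side is less than $B$. Also, $(o|x)_v=(o'|x)_v$ is equivalent to
$$d(o,x)-d(o,v)=d(o',x)-d(o',v). \tag{4.3}$$

(a) Let $R_0=B+2\delta$. Up to the action of $G$, there are finitely many possibilities for a vertex $v\in V$ together with the function $|\cdot|-|v|$ on its $R_0$-ball. So it suffices to show that $g$ matches $v$ if (4.3) holds on that ball.

By symmetry, consider $x$ outside the ball with $(o|x)_v<B$. Let $u\in[v,x]$ satisfy $d(v,u)=R_0$. Then
$$\min\{(o'|x)_v,R_0\}-\delta\le(o'|u)_v=(o|u)_v\le(o|x)_v<B.$$
Thus $(o'|x)_v<B+\delta$. Geodesics from $o$ and from $o'$ to $x$ therefore meet the ball. For $b\in\{o,o'\}$ we obtain
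$$d(b,x)-d(b,v)=\min_{d(v,y)\le R_0}\big(d(b,y)-d(b,v)+d(y,x)\big).$$
The right side is the same for both choices of $b$, so (4.3) holds for $x$.

(b) Equation (4.3) holds for $w$, which gives the assertion about levels. Suppose $(o|x)_w<B$. We have $(o|v)_w=d(v,w)-(o|w)_v>B+\delta$, so hyperbolicity gives $(v|x)_w<B+\delta$. Hence $(x|w)_v=d(v,w)-(v|x)_w>B$. The inequality
$$\min\{(o|x)_v,(x|w)_v\}\le(o|w)_v+\delta<B$$
now shows that $(o|x)_v<B$. So (4.3) holds for both $x$ and $w$, and subtracting gives $(o|x)_w=(o'|x)_w$. The same argument applies with $o$ and $o'$ exchanged. ∎

If $g$ matches $v$, it carries $E(v)$ and $\{\xi:(o|\xi)_v\le A\}$ to the corresponding sets for $gv$. Choose a continuum as in Lemma 4.1 for one vertex of each type, and transport it by matching elements. We obtain *tiles* $T(v)$, for all $v\in V$, that satisfy Lemma 4.1 and
$$T(gv)=gT(v)\qquad\text{whenever $g$ matches $v$.} \tag{4.4}$$

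Say that $v,v'\in V$ *touch* if $|v|=|v'|$ and $T(v)\cap T(v')\ne\emptyset$. Every vertex of $V$ touches itself. Two sets touch if a member of one touches a member of the other. Let $\mathcal G$ be the graph on $V$ whose edges join distinct touching vertices.

**Lemma 4.3.** *There is $c>0$ such that the following hold for $v,v'\in V$ of the same level.*

*(a) If $d(v,v')\le\delta$, they touch. If they touch, then $\rho(v,v')\lesssim r(v)$ and $d(v,v')=O(1)$.*

*(b) If they do not touch, then $\rho(T(v),T(v'))\ge c\,r(v)$.*

*Proof.* Part (a) follows from (4.1), Lemma 4.1 and (2.2).

For (b), let $\eta\in T(v)$ and $\eta'\in T(v')$. We may assume $\rho(\eta,\eta')\le r(v)$. Then $\rho(v,v')\lesssim r(v)$, so $d(v,v')=O(1)$. By Lemma 4.2(a) and (4.4), such quadruples $(v,v',T(v),T(v'))$ form finitely many $G$-orbits. The two tiles are disjoint and compact, so $(\eta|\eta')_v=O(1)$. Therefore $(\eta|\eta')\le|v|+O(1)$. ∎

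For an integer $N\ge1$, let $L(v)$ be the set of vertices of level $|v|+N$ that lie on rays from $o$ to points of $T(v)$. Write $L^j$ for the iterates of this set-valued map. They are defined once part (a) below holds.

**Lemma 4.4.** *For $N$ sufficiently large, the following hold for all $v,v'\in V$.*

*(a) $L(v)$ is a nonempty subset of $V$ that induces a connected subgraph of $\mathcal G$. It lies within distance $N+2B$ of $v$.*

*(b) If $v,v'$ touch, then $L(v)\cap L(v')\ne\emptyset$.*

*(c) If $u\in L^j(v)$ with $j\ge0$, then $(o|u)_v=O(1)$.*

*(d) Suppose $v,v'$ have the same level and do not touch. Then no vertex touches both $L(v)$ and $L(v')$. Moreover, $\rho(u,u')\ge c\,r(v)/2$ for all $u\in L^j(v)$ and $u'\in L^k(v')$ with $j,k\ge1$.*

*(e) If $g$ matches $v$, then $g$ matches each vertex of $L(v)$, and $gL(v)=L(gv)$.*

*Proof.* Implicit constants in this proof are independent of $N$.

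(a) Let $y$ be the vertex of level $|v|$ on a ray from $o$ to $T(v)$. By (2.2), $d(y,v)=O(1)$. So the pairs $(y,T(v))$ form finitely many $G$-orbits. Since tiles are $D$-thick, $L(v)\subset V$ for all $v$ once $N$ is large.

If $\xi,\eta\in T(v)$ and $(\xi|\eta)\ge|v|+N$, then vertices of $L(v)$ on rays to $\xi$ and $\eta$ are $\delta$-close, so they touch. The component of $L(v)$ met by a ray to $\xi$ is therefore a well-defined, locally constant function of $\xi\in T(v)$. Since $T(v)$ is connected, so is $L(v)$.

Finally, for $w\in L(v)$, (4.2) gives $d(v,w)=N+2(o|w)_v\le N+2B$.

(b) Use a ray to a common point of the two tiles.

(c) For $w\in L(v)$ we have $\rho(w,T(v))\lesssim r(w)$ and $\rho(v,w)\lesssim r(v)$. Summing a geometric series gives $\rho(v,u)\lesssim r(v)$ for $u\in L^j(v)$. Now apply (2.2).

(d) The same summation gives $\rho(u,T(v))\lesssim e^{-\varepsilon N}r(v)$ when $j\ge1$, and likewise for $u'$. For large $N$, Lemma 4.3(b) yields the stated lower bound. If one vertex touched both $w\in L(v)$ and $w'\in L(v')$, we would have $\rho(w,w')\lesssim e^{-\varepsilon N}r(v)$. For large $N$ this contradicts the lower bound.

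(e) Take $N\ge2B+\delta$, and let $w\in L(v)$. By (4.2) and Lemma 4.2(b), $g$ matches $w$ and $|gw|=|gv|+N$.

The vertex $w$ lies on a ray from $o$ to $\xi$ if and only if $(o|\xi)_w=0$. Indeed, products are half-integers, so if this product vanishes there are geodesics from $o$ through $w$ whose endpoints tend to $\xi$. A subsequence converges to the required ray. The converse is clear.

Matching preserves this condition, so (4.4) gives $gL(v)\subset L(gv)$. Applying the same argument to $g^{-1}$ gives equality. ∎

Fix such an $N$. By (a), there is an integer $M\ge2$ with $\#L(v)\le M$ for all $v$. Choose a linear order on each $L(v)$ so that the maps in (e) preserve the orders. To do so, choose the order for one vertex of each type and transport it.

## 5. A self-similar sequence of chains

A *chain* is a sequence $v_0,\dots,v_k$ of distinct vertices of $V$, all of the same level, such that $v_i$ touches $v_j$ exactly when $|i-j|\le1$. A chain also carries *colours* $\chi_i\in\{1,\dots,M\}$, with $\chi_i\ne\chi_{i+1}$.

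### The refinement rule

Start with the sets $J_i=L(v_i)$. Perform rounds $1,\dots,M$. In round $\chi$, do the following for each $i$ with $0<i<k$ and $\chi_i=\chi$.

> Replace $J_i$ by a shortest $\mathcal G$-path inside $J_i$ whose first vertex touches the current $J_{i-1}$ and whose last vertex touches the current $J_{i+1}$. Break ties lexicographically, using the order on $L(v_i)$.

Initially, consecutive sets touch by Lemma 4.4(b). They are never changed in the same round, so they continue to touch. Each set is changed at most once, and is connected before that. Hence the required paths exist.

The *refinement* is the concatenation $J_1J_2\cdots J_{k-1}$. Colour each vertex by its position in its path $J_i$. The vertices of $J_i$ are the *children* of $v_i$.

**Lemma 5.1.** *The refinement is a chain. Each $v_i$ with $0<i<k$ has between $2$ and $M$ children.*

*Proof.* By Lemma 4.4(d), no vertex touches both $L(v_{i-1})$ and $L(v_{i+1})$. So $\#J_i\ge2$, and consecutive new colours differ. The same lemma shows that $J_i$ and $J_j$ do not touch when $|i-j|\ge2$.

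By minimality, nonconsecutive vertices of $J_i$ do not touch. Also by minimality, only its first vertex can touch $J_{i-1}$, and only its last can touch $J_{i+1}$. This remains true when those sets later shrink.

Thus the only touching pair between consecutive paths $J_i,J_{i+1}$ consists of the last vertex $x$ of $J_i$ and the first vertex $y$ of $J_{i+1}$. We have $x\ne y$, since otherwise the predecessor of $x$ would touch $J_{i+1}$. ∎

Put $R=2M+2$. Call a vertex of a chain *inner* if the chain has at least $R$ vertices on each side of it.

There is a chain with an inner vertex. Take a $D$-thick continuum containing $\xi_+$ and $\xi_-$. For large $n$, the vertices of level $n$ on rays from $o$ to this continuum form a connected subgraph of $\mathcal G$, as in Lemma 4.4(a). Take a shortest path in this subgraph between vertices on rays to $\xi_+$ and $\xi_-$. Each step has $\rho$-length $\lesssim e^{-\varepsilon n}$, so the number of steps tends to infinity with $n$. Colour the path alternately $1,2$.

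Fix such a chain and refine it repeatedly. Call two inner vertices $v_i$ and $v'_{i'}$ of the resulting chains *equivalent via $g$* if, for all $|j|\le R$,
$$gv_{i+j}=v'_{i'+j},\qquad g\text{ matches }v_{i+j},\qquad\chi_{i+j}=\chi'_{i'+j}.$$

**Lemma 5.2.** *There are finitely many equivalence classes, and children of inner vertices are inner. If two inner vertices are equivalent via $g$, then $g$ maps the children of the first, in order, onto the children of the second. Corresponding children are again equivalent via $g$.*

*Proof.* The class of $v_i$ is determined by the $G$-orbit of the tuple $(v_{i+j})_{|j|\le R}$, together with the types and colours of its entries. Consecutive entries are at bounded distance, so there are finitely many possibilities.

By induction on the rounds, after round $\chi$ the set $J_l$ depends only on the data at positions within $\chi$ of $l$. These data are the ordered sets $L(v_j)$, their touching relations, the colours, and whether a position is an end of the chain.

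So the final paths $J_l$ with $|l-i|\le M+1$ depend only on positions within $2M+1<R$ of $i$. If $v_i$ is inner, none of these positions is an end. By Lemma 4.4(e) and (4.4), an equivalence $g$ preserves all the data and matches every vertex of the sets involved. It therefore carries these paths to the corresponding paths for $v'_{i'}$.

These paths supply at least $2(M+1)=R$ vertices on each side of $J_i$. The remaining assertions follow. ∎

We count a vertex among its own descendants and ancestors. Choose an inner vertex $u_0$ whose descendants represent as few classes as possible. Let $\mathcal D$ be its set of descendants, and $\mathcal D_m$ the $m$th generation. Each $\mathcal D_m$ is a consecutive part of a chain.

By minimality, every vertex of $\mathcal D$ has descendants in all classes represented in $\mathcal D$. By Lemma 5.2 there is therefore an integer $\ell$ with the following property.

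$(\ast)$ *For all $a,b\in\mathcal D$, some descendant of $a$, at most $\ell$ generations below $a$, is equivalent to $b$.*

For $u,u'\in\mathcal D$, consider the last generation in which both have ancestors and these ancestors touch. Call this pair of ancestors $(a,a')$ the *fork* of $(u,u')$.

**Lemma 5.3.** *(a) If $a\in\mathcal D$ is an ancestor of $u$, then $d(a,u)=|u|-|a|+O(1)$ and $(u_0|u)_a=O(1)$.*

*(b) If $(a,a')$ is the fork of $(u,u')$, then $(u|u')_a=O(1)$.*

*(c) There is $D'$ such that every $X$-geodesic between points of $\overline{\mathcal D}:=\{\bar u:u\in\mathcal D\}$ lies in $X_{D'}$.*

*Proof.* The first formula in (a) restates Lemma 4.4(c). Applying it to the three pairs among $u_0,a,u$ gives the second.

For (b), we claim that $(u|u')\le|a|+O(1)$. This is clear if $u$ or $u'$ has level at most $|a|+N$. Otherwise their ancestors of level $|a|+N$ do not touch, and the claim follows from Lemma 4.4(d). Also $(o|u)_a$ and $(o|u')_a$ are bounded, by Lemma 4.4(c) and $d(a,a')=O(1)$. Now use (2.1).

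For (c), part (a) shows that the points $\bar a$, as $a$ runs through the ancestors of $u$ in $\mathcal D$, form a uniform quasi-geodesic of depth zero. By stability of quasi-geodesics, every geodesic $[\bar u_0,\bar u]$ has uniformly bounded depth. Slimness of the triangle with vertices $\bar u_0,\bar u,\bar u'$ finishes the proof. ∎

## 6. Comparison with the hyperbolic plane

The construction of $\mathcal D$ did not involve an admissible metric. Now let $\sigma$ be either an admissible metric or the restriction of $d$ to $G$. Lemma 2.2(b) holds trivially in the second case. For vertices, write $\sigma(u,u')=\sigma(\bar u,\bar u')$. This is $G$-invariant.

Let $Q=[0,1]\times(0,1]$, regarded as a subset of the upper half-plane model of $\mathbb H^2$.

**Proposition 6.1.** *There are $\kappa>0$ and a map $z:\mathcal D\to Q$, with coarsely dense image in $Q$, such that*
$$d_{\mathbb H^2}(z(u),z(u'))=\kappa\,\sigma(u,u')+O(1).$$

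*Proof.* Put $h(u)=\sigma(u_0,u)$. Touching vertices are at bounded $\sigma$-distance, and so are a parent and its child. Lemmas 5.3 and 2.2(b) give
$$\sigma(a,u)=h(u)-h(a)+O(1)\qquad\text{if $a$ is an ancestor of $u$,} \tag{6.1}$$
$$\sigma(u,u')=h(u)+h(u')-2h(a)+O(1)\qquad\text{if $(a,a')$ is the fork of $(u,u')$.} \tag{6.2}$$
Let $\mathcal D_m(a)$ be the set of descendants $m$ generations below $a$. For $u\in\mathcal D_m(a)$ we have $d(a,u)\ge mN$. Since $d\le d_S$ on $G$, there is $C_1$ with
$$m/C_1-C_1\le\sigma(a,u)\le C_1m. \tag{6.3}$$

**The exponent.** For $s\ge0$, put
$$\Sigma_m(a,s)=\sum_{u\in\mathcal D_m(a)}e^{-s\sigma(a,u)}.$$
Fix $s$ for the moment, and allow constants to depend on it. Every vertex has between $2$ and $M$ children, all at bounded distance from it. So $\Sigma_{m+1}(a,s)\asymp\Sigma_m(a,s)$.

By Lemma 5.2, equivalent vertices have equal sums. Given $a,b\in\mathcal D$, use $(\ast)$ to find $b'\in\mathcal D_j(a)$ equivalent to $b$, with $j\le\ell$. Then
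$$\Sigma_m(b,s)=\Sigma_m(b',s)\lesssim\Sigma_{m+j}(a,s)\lesssim\Sigma_m(a,s).$$
By symmetry, the sums for any two vertices are comparable, uniformly in $m$. Together with (6.1), this gives
$$\Sigma_{m+k}(u_0,s)\asymp\sum_{a\in\mathcal D_m}e^{-sh(a)}\,\Sigma_k(a,s)\asymp\Sigma_m(u_0,s)\,\Sigma_k(u_0,s).$$
Thus $\log\Sigma_m(u_0,s)$ is additive in $m$ up to a bounded error. Fekete's lemma, applied from above and from below, gives a number $\Phi(s)$ such that
$$\Sigma_m(a,s)\asymp e^{m\Phi(s)}\qquad\text{uniformly in $a$ and $m$.}$$
By (6.3), $\Phi$ is $C_1$-Lipschitz and $\Phi(s)\le\log M-s/C_1$. Also $\Phi(0)\ge\log2$. So there is $\kappa>0$ with $\Phi(\kappa)=0$. For this value,
$$\Sigma_m(a,\kappa)\asymp1. \tag{6.4}$$

**The intervals.** For $a\in\mathcal D_m$ and $n\ge m$, put
$$\mu_n(a)=\sum_{u\in\mathcal D_{n-m}(a)}e^{-\kappa h(u)}.$$
By (6.1) and (6.4), $\mu_n(a)\asymp e^{-\kappa h(a)}$. Pass to a subsequence along which $\mu_n(a)/\mu_n(u_0)$ converges for every $a$, and call the limit $\mu(a)$. Then
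$$\mu(u_0)=1,\qquad\mu(a)=\sum_{b\in\mathcal D_1(a)}\mu(b),\qquad\mu(a)\asymp e^{-\kappa h(a)}. \tag{6.5}$$
In particular, touching vertices have comparable values of $\mu$, as do a parent and its child.

Put $I(u_0)=[0,1]$. Inductively, divide $I(a)$ into closed intervals $I(b)$ of length $\mu(b)$, one for each child $b$, in the order of the chain. Let $x(u)$ be the midpoint of $I(u)$, and define
$$z(u)=(x(u),\mu(u)).$$

**Distances.** Let $(a,a')$ be the fork of $(u,u')$. We claim that
$$\max\{|x(u)-x(u')|,\ \mu(u),\ \mu(u')\}\asymp\mu(a). \tag{6.6}$$
The upper bound holds because $I(u)$ and $I(u')$ lie in the interval $I(a)\cup I(a')$.

The lower bound is clear if $u=a$ or $u'=a'$. Otherwise, the ancestors $b,b'$ in the generation after the fork do not touch. Some neighbour $b''\in\mathcal D$ of $b$ then lies strictly between them in the chain. Hence $|x(u)-x(u')|\ge\mu(b'')\asymp\mu(a)$. This proves (6.6).

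In the upper half-plane,
$$\cosh d_{\mathbb H^2}\big((x,y),(x',y')\big)=\frac{(x-x')^2+y^2+y'^2}{2yy'}.$$
So (6.6), (6.5) and (6.2) give
$$d_{\mathbb H^2}(z(u),z(u'))=\log\frac{\mu(a)^2}{\mu(u)\mu(u')}+O(1)=\kappa\,\sigma(u,u')+O(1).$$

**Density.** Given $(x,y)\in Q$, follow a line of descent from $u_0$ whose intervals contain $x$. Their lengths start at $1$ and tend to $0$, and consecutive lengths are comparable. So one of these intervals $I(u)$ has length comparable to $y$. Then $z(u)$ is at bounded distance from $(x,y)$. ∎

## 7. Proofs of the main results

**Proof of Theorem B.** Choose a line of descent $u_0,u_1,u_2,\dots$ such that $u_2$ is neither first nor last in $\mathcal D_2$. This is possible because $\#\mathcal D_2\ge4$. Fix a nonprincipal ultrafilter on $\mathbb N$, and use "almost all" with respect to it. Define
$$\Pi=\{g\in G:\ \bar u_kg\in\overline{\mathcal D}\text{ for almost all }k\}.$$
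This set does not depend on $\sigma$.

*$\Pi$ is a rough plane.* Let $\sigma$, $\kappa$ and $z$ be as in Section 6. Choose $\psi:Q\to\mathcal D$ with $d_{\mathbb H^2}(z(\psi(x)),x)=O(1)$. Fix $x_0\in\mathbb H^2$, and choose isometries $\phi_k$ of $\mathbb H^2$ with $\phi_k(x_0)=z(u_k)$.

For $k\ge2$, the first coordinate of $z(u_k)$ lies in the compact interval $I(u_2)\subset(0,1)$. The second coordinate tends to zero. Hence every ball in $\mathbb H^2$ lies in $\phi_k^{-1}Q$ for all large $k$. On $\phi_k^{-1}Q$, define
$$f_k(x)=\bar u_k^{-1}\,\overline{\psi(\phi_kx)}.$$
By Proposition 6.1, these maps satisfy (1.1) with a common constant, and $\sigma(1,f_k(x_0))=O(1)$.

Balls for $\sigma$ are finite. So for each $x$ there is an element $f(x)$ equal to $f_k(x)$ for almost all $k$. The map $f$ takes values in $\Pi$ and satisfies (1.1).

Let $g\in\Pi$. For almost all $k$, write $\bar u_kg=\bar w_k$ with $w_k\in\mathcal D$. The points $\phi_k^{-1}z(w_k)$ lie within $\kappa\sigma(1,g)+O(1)$ of $x_0$. So almost all of them lie within distance $1$ of some fixed point $x$. Proposition 6.1 gives $\sigma(g,f(x))=O(1)$, with a bound independent of $g$. Thus $f$ has coarsely dense image in $\Pi$, and $\Pi$ is a rough plane.

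*$\Pi$ is Morse.* Every pair of points of $\Pi$ is a translate of a pair in $\overline{\mathcal D}$. By Lemma 5.3(c), every $X$-geodesic between them lies in $X_{D'}$. The case $\sigma=d$ above shows that $\Pi$ is at finite Hausdorff distance from a quasi-isometrically embedded $\mathbb H^2$ in $X$. So $\Pi$ is quasiconvex in $X$. By Lemma 2.2(a), quasi-geodesics of $G$ with endpoints in $\Pi$ stay uniformly close to $\Pi$ for $d$, and hence for $d_S$.

*$\Pi$ is transversal.* Let $g,g'\in\Pi$ lie within distance $m$ of one peripheral coset. Take vertical rays in its horoball starting within $m$ of $g$ and of $g'$. By slimness, $[g,g']$ lies in the $O(m+\delta)$-neighbourhood of these two rays. Since $[g,g']\subset X_{D'}$, each of its vertices is within $O(m+\delta+D')$ of $g$ or $g'$. This bounds $d(g,g')$, and hence $d_S(g,g')$, in terms of $m$. ∎

**Proof of Theorem A.** A virtually free group contains no quasi-isometrically embedded $\mathbb H^2$, so it contains no rough plane.

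Suppose $G$ is hyperbolic and not virtually free. By Dunwoody's theorem [D], a finitely presented group is the fundamental group of a finite graph of groups with finite edge groups and finite or one-ended vertex groups. As in [BK], some vertex group $G_0$ is one-ended, and it is quasiconvex and hyperbolic. Theorem B with $\mathcal P=\emptyset$ gives a rough plane in $G_0$.

Let $\sigma$ be admissible on $G$. Its rough geodesics between points of $G_0$ stay uniformly close to $G_0$, so they can be moved into $G_0$ with bounded error. Hence $\sigma$ restricts to an admissible metric on $G_0$. The rough plane in $G_0$ is therefore a rough plane in $G$. ∎

**Proof of Corollary 1.** Apply Theorem A to the orbit metric from $Y$. By (1.1), the resulting map $f:\mathbb H^2\to Y$ multiplies Gromov products by $1/\kappa$, up to an additive constant. It extends to the boundaries with the same property. In the disc model, based at the centre, $e^{-(\xi|\eta)}\asymp|\xi-\eta|$. So a visual metric $\rho_Y$ with parameter $\varepsilon_Y$ satisfies
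$$\rho_Y(f\xi,f\eta)\asymp|\xi-\eta|^{\varepsilon_Y/\kappa}.\qquad∎$$

**Proof of Corollary 2.** By Dunwoody's theorem, each peripheral subgroup splits over finite groups with finite or one-ended vertex groups. It is hyperbolic relative to these vertex groups, which are finitely generated.

If each peripheral subgroup of $G$ is itself relatively hyperbolic, then $G$ is hyperbolic relative to the union of their peripheral families [DS, Corollary 1.14]. After discarding finite members, we find that $G$ is hyperbolic relative to a family of one-ended subgroups of the original peripheral subgroups. This family satisfies the hypotheses of Theorem B.

For the last assertion, the peripheral subgroups of a finitely presented relatively hyperbolic group are finitely presented [DG]. An infinite finitely generated group with property FA has no splittings, and so is one-ended by Stallings' theorem. ∎
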